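\documentclass[a4paper,onecolumn,11pt]{IEEEtran}

\usepackage{amsmath,amssymb}
\usepackage{amsthm}
\allowdisplaybreaks

\newcommand{\F}{\mathbb{F}}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gd}{\delta}
\newcommand{\gw}{\omega}
\renewcommand{\phi}{\varphi}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\wt}{\mathrm{wt}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\LM}{lm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Unique and List Decoding of Dual BCH Codes \\ via Interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm that decodes the duals of binary primitive BCH codes up to half of the Carlitz--Uchiyama bound, whenever this bound is positive. Asymptotically it corrects a fraction $1/4$ of errors, where the best earlier algorithm corrects $1/8$. A second algorithm list decodes the code of length $q$ and degree $d\le q^{\epsilon^2}$ from a fraction $1/2-\epsilon$ of errors, in time bounded by a fixed polynomial in $q$. A third recovers a squarefree polynomial of degree $d$ from its quadratic character values when fewer than $q/4-(d+1)\sqrt q/2$ of them are wrong. All three take votes among the leading terms of an interpolation space.
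\end{abstract}

\section{Introduction}

The duals of binary primitive BCH codes are among the oldest explicit codes of relative distance close to one half. A codeword lists the traces of the values of a polynomial of degree at most $d$ on the field with $q=2^m$ elements. For odd $d$, Carlitz and Uchiyama \cite{carlitz} deduced from Weil's theorem that the minimum distance is at least
\[
	\nu(d)=\frac q2-\frac{d-1}{2}\sqrt q .
\]
Unlike the BCH bound, this bound of 1957 was not followed by a decoding algorithm. Decoding in a Reed--Muller supercode corrects only $O(q/d)$ errors. The local methods of \cite{kl,ks,kosa} correct a constant fraction of errors, but they take polynomial time only for $d=O(\log q/\log\log q)$; see the account in \cite{kopparty}.

Kopparty \cite{kopparty} recently broke this impasse by combining Stepanov's method \cite{stepanov,schmidt} with Berlekamp--Welch decoding. His algorithm corrects a fraction $1/8-\epsilon$ of errors in polynomial time, for $d$ up to a constant multiple of $\epsilon\sqrt q$, and he obtained the same for the quadratic character in odd characteristic. Gaborit and Lebacque \cite{gaborit} adapted the method to quadratic residue codes, where the polynomial is split and its character values are exact outside its roots. Two questions remain. One is whether dual BCH codes can be decoded efficiently up to half of $\nu(d)$. The other is whether, when $d$ is a power of $q$, they can be list decoded efficiently from nearly one half of errors. Table~\ref{tab} compares the fraction of errors corrected in \cite{kopparty} with the fractions obtained here, omitting $o(1)$ terms. Entries above $1/4$ refer to list decoding.

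\begin{table}[ht]
\centering
\[
\begin{array}{|c|c|c|c|c|}
\hline
d & o(q^{1/2}) & o(q^{1/4}) & o(q^{1/6}) & q^{\epsilon^2}\\ \hline
\text{Kopparty} & 1/8 & 1/8 & 1/8 & 1/8\\
\text{this paper} & 1/4 & 5/16 & 11/32 & 1/2-\epsilon\\ \hline
\end{array}
\]
\caption{}\label{tab}
\end{table}

For algebraic geometry codes, the gap between the basic decoder and half of the designed distance was closed by the majority voting of Feng and Rao \cite{fengrao} and Duursma \cite{duursma}. Lee, Bras-Amor\'os, and O'Sullivan \cite{lbo} found its interpolation form. They give the variable $z$ the weight of the highest unknown term of the message, so that the lower terms cannot disturb the leading terms of the interpolation module. These leading terms vote for one coefficient, which is subtracted, and the weight is lowered. The method was related to general Feng--Rao decoding in \cite{gmr}, and extended in \cite{mrg} to a list decoder that follows every value with enough votes. It needs a distance bound that comes from counting leading terms, and a character sum estimate does not offer one.

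In this paper, we answer both questions by carrying the idea of \cite{lbo} over to dual BCH codes. We show that the Carlitz--Uchiyama bound, with its exact constant, is a count of leading terms once every point is taken with multiplicity about $\sqrt q$. Majority voting then corrects every error of weight less than $\nu(d)/2$. To go further we change the ballot. The order of the terms is adapted to several partial messages at once, each leading term votes for a set of them, and the partial message with the fewest votes is discarded. This keeps the number of partial messages polynomial.

Several ingredients have earlier sources. Expansion in powers of $x^q-x$ belongs to Stepanov's method, and its use in decoding is due to \cite{kopparty}. Bounding the distance of a cyclic code by a rank goes back to \cite{vlw}, and such bounds were studied for dual BCH codes in \cite{augot}. The count behind our list decoder is in the spirit of Smolensky's degree argument \cite{smolensky} and of the decoding of Reed--Muller codes from random errors in \cite{ssv}.

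Section~\ref{sec_prelim} fixes notation, and \cite{ms} may be consulted for background on BCH codes. Sections~\ref{sec_unique} and~\ref{sec_list} contain the unique decoder and the list decoder, with their proofs. Section~\ref{sec_quad} treats the quadratic character, and Section~\ref{sec_final} notes what is left open. None of the proofs uses Weil's theorem.

\section{Preliminaries}\label{sec_prelim}

Let $\F$ be the field with $q$ elements, where $q=2^m$ until Section~\ref{sec_quad}, and let $\Tr:\F\to\F_2$ be the trace. Vectors of length $q$ are regarded as functions on $\F$. For odd $s\ge1$ let $L_s$ be the $\F$-span of $x,x^3,\dots,x^s$, and let $L_{-1}=\set{0}$. Put $\ev(g)=(\Tr g(\ga))_{\ga\in\F}$ and
\[
	C_s=\set{\ev(g)+\gw_0\mid g\in L_s,\ \gw_0\in\F_2}.
\]
As $\Tr(\ga^2)=\Tr(\ga)$, the code $C_s$ contains $\ev(g)$ for every polynomial $g$ of degree at most $s$. We fix an odd $d\ge1$ with $\nu(d)>0$, that is, with $d-1<\sqrt q$. Shortening $C_d$ at $\ga=0$ gives the dual of the primitive BCH code of designed distance $d+2$, so it suffices to decode $C_d$. All algorithms are deterministic, and all errors are worst case.

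Consider a finite-dimensional vector space with a totally ordered basis. The \emph{leading monomial} $\LM(f)$ of $f\ne0$ is the largest basis element occurring in $f$. For a subspace $I$, let $\LM(I)$ be the set of leading monomials of its nonzero elements. Gaussian elimination produces an \emph{echelon basis} of $I$, that is, a basis with distinct leading monomials. These monomials exhaust $\LM(I)$. Hence
\begin{equation}\label{eq_lm}
	|\LM(I)|=\dim I,\qquad \LM(J)\subset\LM(I)\ \text{ for } J\subset I.
\end{equation}
Echelon bases will play the part that Gr\"obner bases play in \cite{lbo}. We also need the classical fact about Moore matrices.

\begin{lem}\label{lem_moore}
Let $\sigma$ be an automorphism of $\F$ with fixed field $\F_0$. If $\lambda_1,\dots,\lambda_n\in\F$ are linearly independent over $\F_0$, then the matrix $(\sigma^i(\lambda_l))$, with $1\le l\le n$ and $0\le i<n$, is invertible.
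\end{lem}

\begin{IEEEproof}
The case $n=1$ is clear. Suppose $\sum_l a_l\sigma^i(\lambda_l)=0$ for $0\le i<n$ is a nontrivial relation, where we may assume $a_n=1$. Apply $\sigma$ to the $i$th equation and subtract the result from the next equation. This gives $\sum_{l<n}(a_l-\sigma(a_l))\sigma^i(\sigma(\lambda_l))=0$ for $0\le i<n-1$. By induction all $a_l$ lie in $\F_0$, and then the equation for $i=0$ contradicts independence.
\end{IEEEproof}

\section{Unique Decoding}\label{sec_unique}

Choose an odd positive integer $M=2\kappa+1$ with $|M-\sqrt q|\le1$. Then
\begin{equation}\label{eq_M}
	q+M^2-1\le 2M\sqrt q,\qquad \kappa\le\sqrt q/2.
\end{equation}
Let $u=x^q-x$ and $R=\F[x]/(u^M)$. The products $x^iu^j$ with $0\le i<q$ and $0\le j<M$ are monic of distinct degrees $i+qj$, so they form a basis of $R$. We write $f[\phi]$ for the coefficient of the basis element $\phi$ in $f\in R$.

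The \emph{lift} of a vector $v$ is the element $\hat v\in R$ with
\[
	\hat v\equiv v(\ga) \pmod{(x-\ga)^M}\quad\text{for all }\ga\in\F .
\]
By the Chinese remainder theorem, the lift exists, is unique, and is additive in $v$. Moreover, multiplication by $\hat v$ on $R$ has rank $M\wt(v)$.

\subsection{Voting for a Coefficient}

Let $s=2\gamma+1$ with $1\le s\le d$, and suppose
\[
	v=c+e,\qquad c=\ev(g)+\gw_0,\qquad g\in\gw_sx^s+L_{s-2}.
\]
We want to find $\gw_s$, which may be zero. Besides the ordinary degree, we use the weighted degree
\[
	\gd_s(x^iu^j)=i-2\gamma j\qquad(i,j\ge0).
\]
The lift of a codeword is a sum of two parts, and each of the two degrees controls one part.

\begin{lem}\label{lem_split}
We have $\hat c=G+Y$ in $R$, where $G$ is $\gw_s^{q/2}x^{sq/2}$ plus a polynomial of degree less than $sq/2$, and $Y$ is a linear combination of products $x^iu^j$ with $\gd_s(x^iu^j)\le0$.
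\end{lem}

\begin{IEEEproof}
Let $G=\gw_0+g+g^2+g^4+\dots+g^{q/2}$. It has the stated form, and $G(\ga)=c(\ga)$ for $\ga\in\F$. Let
\[
	H=G^2+G=g(x)^q+g(x)=g(x+u)+g(x).
\]
Then $H$ is a combination of products $x^iu^j$ with $j\ge1$ and $i\le s-j\le(s-1)j=2\gamma j$. Choose $n\ge1$ with $2^n\ge M$ and let $Y=H+H^2+H^4+\dots+H^{2^{n-1}}$. Then $Y$ has the stated form, and $G+Y=G^{2^n}$. Finally $G^{2^n}-c(\ga)=(G-c(\ga))^{2^n}$ is divisible by $(x-\ga)^M$.
\end{IEEEproof}

For $\phi=x^iu^j$ let $\phi'=x^{i+q/2}u^{j+\gamma}$, so that $\deg\phi'=\deg\phi+sq/2$. Let $\theta=q/2-2\gamma\kappa$, and define
\[
	\Omega_s=\set{\phi=x^iu^j\mid 0\le i<q/2,\ \ 0\le j<M-\gamma,\ \ \gd_s(\phi)<\theta\le\gd_s(\phi')}.
\]
For $\phi\in\Omega_s$, both $\phi$ and $\phi'$ belong to the basis of $R$.

\begin{lem}\label{lem_count}
We have $|\Omega_s|\ge M\nu(s)$.
\end{lem}

\begin{IEEEproof}
The two conditions on $\gd_s$ read
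\[
	i<q/2-2\gamma(\kappa-j),\qquad i\ge2\gamma(j+\gamma-\kappa).
\]
The first excludes at most $\sum_{j=0}^{\kappa}2\gamma(\kappa-j)=\gamma\kappa(\kappa+1)$ pairs $(i,j)$. The second excludes at most the same number, since $j+\gamma\le2\kappa$. As $4\kappa(\kappa+1)=M^2-1$, we obtain from \eqref{eq_M}
\[
	|\Omega_s|\ge\frac{(M-\gamma)q}{2}-\frac{\gamma(M^2-1)}{2}
	=\frac{Mq}{2}-\frac{\gamma}{2}(q+M^2-1)
	\ge M\Bigl(\frac q2-\gamma\sqrt q\Bigr),
\]
which is the assertion.
\end{IEEEproof}

List $\Omega_s$ as $\phi_1,\dots,\phi_N$ in order of increasing ordinary degree. Let $V_k$ be the span of $\phi_1,\dots,\phi_k$, and let $V=V_N$. With a vector $v$ we associate the linear map
\[
	T_v:V\to V,\qquad T_v(f)=\sum_{k=1}^N(\hat vf)[\phi_k']\,\phi_k .
\]
Then $T_v=T_c+T_e$, and the rank of $T_e$ is at most $M\wt(e)$.

\begin{prop}\label{prop_tri}
For $1\le k\le N$, we have $T_c(\phi_k)\in\gw_s^{q/2}\phi_k+V_{k-1}$.
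\end{prop}

\begin{IEEEproof}
By Lemma~\ref{lem_split}, $Y\phi_k$ is a combination of products $x^iu^j$ with $\gd_s(x^iu^j)<\theta$. Those with $j\ge M$ vanish in $R$. The others satisfy
\[
	i<\theta+2\gamma(M-1)=q/2+2\gamma\kappa\le q,
\]
because $2\gamma<\sqrt q$ and $\kappa\le\sqrt q/2$. So they are basis elements. None of them is a $\phi_l'$, as $\gd_s(\phi_l')\ge\theta$. Thus $Y$ contributes nothing to $T_c(\phi_k)$.

The polynomial $G\phi_k-\gw_s^{q/2}\phi_k'$ has degree less than $\deg\phi_k'$. Hence it involves $\phi_l'$ only for $l<k$.
\end{IEEEproof}

If $\gw_s\ne0$, then $T_c$ is invertible, so $M\wt(c)\ge N\ge M\nu(s)$. This is the Carlitz--Uchiyama bound. To decode, we form the interpolation space
\[
	I_v=\set{fz+T_v(f)\mid f\in V}\subset Vz\oplus V .
\]
An element of $I_v\cap(V_kz\oplus V_k)$ has the form $(az+b)\phi_k$ modulo $V_{k-1}z\oplus V_{k-1}$. Let $W_k$ be the space of the polynomials $az+b$ that arise in this way. We say that the index $k$ \emph{votes for} $w\in\F$ if $W_k$ is spanned by $z+w^{q/2}$. As $w\mapsto w^{q/2}$ is a bijection of $\F$, an index casts at most one vote.

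\begin{prop}\label{prop_vote}
If $2\wt(e)<\nu(s)$, then $\gw_s$ gets more votes than all other elements of $\F$ together.
\end{prop}

\begin{IEEEproof}
The $W_k$ are the successive quotients of a filtration of $I_v$, so $\sum_k\dim W_k=N$. Hence there are as many indices with $\dim W_k=0$ as with $\dim W_k=2$. Call this number $n$.

Let $t=M\wt(e)$. If $f\in\ker T_e$ and $\LM(f)=\phi_k$, then $T_v(f)=T_c(f)$, and Proposition~\ref{prop_tri} shows that $z+\gw_s^{q/2}\in W_k$. By \eqref{eq_lm}, this membership holds for at least $N-t$ indices. So $\gw_s$ gets at least $N-t-n$ votes.

The membership fails for at most $t$ indices, and these include the $n$ indices with $W_k=0$. So the other elements get at most $t-n$ votes in total. Lemma~\ref{lem_count} gives $N>2t$, which completes the proof.
\end{IEEEproof}

\subsection{Decoding Algorithm}

\paragraph{Initialization} Let $v^{(d)}$ be the received vector. Perform the next three steps for $s=d,d-2,\dots,1$.

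\paragraph{Interpolation} List $\Omega_s$, and compute an echelon basis of $I_{v^{(s)}}$ for the order
\[
	\phi_1<\phi_1z<\phi_2<\phi_2z<\dots<\phi_N<\phi_Nz .
\]
The basis elements with leading monomial $\phi_k$ or $\phi_kz$ give a basis of $W_k$.

\paragraph{Voting} Let $w_s$ be an element of $\F$ with the most votes.

\paragraph{Subtraction} Let $v^{(s-2)}=v^{(s)}-\ev(w_sx^s)$.

\paragraph{Termination} Let $w_0$ be the more frequent symbol of $v^{(-1)}$, and output $(w_0,w_1,w_3,\dots,w_d)$.

\subsection{Proof of the Algorithm}

\begin{thm}\label{thm_unique}
Let the received vector be $\ev(\gw_1x+\gw_3x^3+\dots+\gw_dx^d)+\gw_0+e$. If
\[
	2\wt(e)<\frac q2-\frac{d-1}{2}\sqrt q,
\]
then the algorithm outputs $(\gw_0,\gw_1,\gw_3,\dots,\gw_d)$. It uses $O(dq^{9/2})$ operations in $\F$.
\end{thm}

\begin{IEEEproof}
Suppose the coefficients above $x^s$ have been found. Then $v^{(s)}=\ev(\gw_1x+\dots+\gw_sx^s)+\gw_0+e$. As $\nu(s)\ge\nu(d)$, Proposition~\ref{prop_vote} gives $w_s=\gw_s$. At the end $v^{(-1)}=\gw_0+e$, and so $w_0=\gw_0$. Each of the $(d+1)/2$ iterations forms and reduces matrices with $O(Mq)=O(q^{3/2})$ rows and columns, at a cost of $O(q^{9/2})$.
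\end{IEEEproof}

As an example, take $q=16$, $s=3$, and $M=3$. Then $\theta=6$ and
\[
	\Omega_3=\set{1,x,\dots,x^5,\ x^2u,x^3u,\dots,x^7u},
\]
which has $12=M\nu(3)$ elements. The $\phi_k'$ are $x^8u,\dots,x^{13}u$ and $x^{10}u^2,\dots,x^{15}u^2$. For $c=\ev(x^3)$ we have in $R$
\[
	G=x^8u+x^{12}+x^9+x^6+x^3,\qquad Y=x^2u+(x^4+x)u^2 .
\]
The products $Y\phi_k$ reach $x^7u$ and $x^9u^2$, just short of the $\phi_l'$, while the term $x^8u$ of $G$ gives the diagonal of $T_c$. For $q=256$ and $d=7$, the choice $M=15$ gives $|\Omega_7|=1200=15\cdot80$. The algorithm corrects $39$ errors in this code, whereas the third order Reed--Muller code containing it corrects $15$.

\section{List Decoding}\label{sec_list}

Let $K\ge2$ be an even integer, and let $k=K-1$ and $Q=2^{\lfloor m/K\rfloor}$. We assume $K^2d<Q$. The decoding radius will be
\begin{equation}\label{eq_tau}
	\tau=\frac q2(1-\gb)\Bigl(1-\frac{K^2d}{Q}\Bigr),\qquad \gb=2^{-K}\binom{K}{K/2}.
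\end{equation}
Let $\F_0=\set{\ga\in\F\mid\ga^Q=\ga}$.

No multiplicities are used in this section. We work in the ring $A=\F[x]/(x^q-x)$ of functions from $\F$ to $\F$, which contains all binary vectors. Put $x_i=x^{Q^{i-1}}$ for $1\le i\le K$, and put $Q_1=\dots=Q_k=Q$ and $Q_K=q/Q^k\ge Q$. Then $x_i^{Q_i}=x_{i+1}$ in $A$, with indices modulo $K$. The ring $A$ has the basis of \emph{reduced} monomials
\[
	x^a=x_1^{a_1}\cdots x_K^{a_K},\qquad 0\le a_i<Q_i,\quad a=\sum_ia_iQ^{i-1}<q .
\]
A \emph{mark} of such a monomial is an index $i\le k$ with $a_i\ge Q/2$.

Let $\rho=Kd/2$. A \emph{seed} is a reduced monomial $x^p$ with $p_i<Q/2-\rho$ for $i\le k$ and $p_K<Q_K-\rho$. Let $N$ be $2^k$ times the number of seeds. Then
\begin{equation}\label{eq_N}
	N=(Q-2\rho)^k(Q_K-\rho)\ge q\Bigl(1-\frac{Kd}{Q}\Bigr)^K\ge q\Bigl(1-\frac{K^2d}{Q}\Bigr).
\end{equation}

In $A$ we have $\ev(\lambda x^t)=\sum_{j=0}^{m-1}\lambda^{2^j}x^{t2^j}$. We call $x^{t2^j}$, with $t$ odd, $1\le t\le d$, and $0\le j<m$, a \emph{factor of degree} $t$. Its \emph{block} is the index $i$ with $Q^{i-1}\le2^j<Q^{i-1}Q_i$. A factor in block $i$ is a power of $x_i$ with exponent at most $dQ_i/2$.

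\subsection{Elimination by Voting}

We first show that each factor can create at most one mark.

\begin{lem}\label{lem_carry}
Let $x^a$ be the reduced form of the product of a seed $x^p$ and $n\le K$ factors. Then every mark of $x^a$ is the block of one of the factors. If $x^a$ has $n$ marks, then $a$ is the sum of $p$ and the exponents $t2^j$ of the factors.
\end{lem}

\begin{IEEEproof}
Write the product as $\prod_ix_i^{p_i+n_i}$, where $n_i\le\rho Q_i$ comes from the factors in block $i$. Reduce it by repeatedly replacing some $x_i^{Q_i}$ with $x_{i+1}$. This process ends, since the sum of the exponents drops at each step. If $c_i$ replacements have been made at $i$ so far, then the exponent of $x_i$ is
\[
	p_i+n_i+c_{i-1}-Q_ic_i\ge0 .
\]
If $c_{i-1}\le\rho$, then $p_i+c_{i-1}<Q_i$, and hence $c_i\le\rho$. By induction on the number of steps, no $c_i$ ever exceeds $\rho$.

If a block $i\le k$ contains no factor, then $a_i\le p_i+\rho<Q/2$, so $i$ is not a mark. If there are $n$ marks, then block $K$ contains no factor, and $p_K+\rho<Q_K$ forces $c_K=0$. The other replacements do not change the exponent of $x$.
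\end{IEEEproof}

Now let $s$ be odd, $1\le s\le d$. We call $g_1,\dots,g_k\in L_d$ \emph{admissible} if their degrees satisfy $s\le s_1\le\dots\le s_k$ and, among those of any one degree, the leading coefficients $\lambda_l$ are linearly independent over $\F_0$. Fix admissible $g_1,\dots,g_k$, and let
\[
	r_0=0,\qquad r_l=\ev(g_l),\qquad r_S=\prod_{l\in S}r_l\quad\text{for }S\subset\set{1,\dots,k}.
\]
Given a vector $v$, we will find one of the $K$ cosets $r_l+C_{s-2}$ that is far from $v$.

The order on terms depends on the degrees $s_l$. For $1\le i\le k$ let $\ell_i(t)=tQ^i/2-\eta_i$, where $\eta_1=0$ and $\eta_{i+1}$ is chosen so that $\ell_i$ and $\ell_{i+1}$ agree at $t=(s_i+s_{i+1})/2$. Let $\Phi(t)=\max_i\ell_i(t)$, a strictly increasing function. Then
\begin{equation}\label{eq_env}
	\ell_i(s_l)=\Phi(s_l)\iff s_i=s_l .
\end{equation}
Indeed, $\ell_{i+1}(s_l)-\ell_i(s_l)$ has the sign of $2s_l-s_i-s_{i+1}$. This is positive if $s_i<s_l$, negative if $s_{i+1}>s_l$, and zero otherwise.

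The \emph{weight} of a reduced monomial $x^a$ with set of marks $T$ is the pair
\[
	\gd(x^a)=\Bigl(|T|,\ a-\sum_{i\in T}\eta_i\Bigr),
\]
and pairs are compared lexicographically. For $f\in A$, let $\gd(f)$ be the largest weight of a monomial of $f$, with $\gd(0)=-\infty$. The \emph{top part} of $f$ is the sum of its terms of that weight.

\begin{lem}\label{lem_top}
The $N$ products $x^pr_S$, where $x^p$ is a seed and $S\subset\set{1,\dots,k}$, have linearly independent top parts. Moreover,
\begin{align}
	\gd(x^pr_S)&=\Bigl(|S|,\ p+\sum_{l\in S}\Phi(s_l)\Bigr),\label{eq_wt1}\\
	\gd(x^pr_Sh)&\le\gd(x^pr_S)+(1,\Phi(s-2))\quad\text{for all }h\in C_{s-2}.\label{eq_wt2}
\end{align}
\end{lem}

\begin{IEEEproof}
The product of $x^p$ and $n\le K$ factors of degrees $t_1,\dots,t_n$ has weight at most
\begin{equation}\label{eq_prod}
	(n,\ p+\Phi(t_1)+\dots+\Phi(t_n)).
\end{equation}
This is clear if it has fewer than $n$ marks. Otherwise, by Lemma~\ref{lem_carry}, the factors lie in distinct blocks, which are the marks. A factor $x^{t2^j}$ in block $i$ then adds $t2^j-\eta_i\le\ell_i(t)\le\Phi(t)$ to the second component.

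Expand $x^pr_S$ by taking one factor from each $r_l$, $l\in S$. By \eqref{eq_prod}, no product exceeds the right side of \eqref{eq_wt1}. By \eqref{eq_env}, a product can attain it only if the factor from $r_l$ is $x^{s_lQ^{\pi(l)}/2}$ for an injection $\pi:S\to\set{1,\dots,k}$ with $s_{\pi(l)}=s_l$. Conversely, for such $\pi$ and $T=\pi(S)$, the product is
\[
	\psi_{p,T}=x^p\prod_{i\in T}x_i^{Q/2}x_{i+1}^{(s_i-1)/2}.
\]
As $(s_i-1)/2\le\rho$, this monomial is reduced and has set of marks $T$. So it does attain the right side of \eqref{eq_wt1}.

Let $\Lambda$ be the $k\times k$ matrix with $\Lambda_{l,i}=\lambda_l^{Q^i/2}$ if $s_i=s_l$, and $\Lambda_{l,i}=0$ otherwise. As the characteristic is two, the terms just found add up to
\begin{equation}\label{eq_top}
	\sum_{|T|=|S|}\det(\Lambda_{S,T})\,\psi_{p,T},
\end{equation}
where $\Lambda_{S,T}$ is the submatrix with rows $S$ and columns $T$. The matrix $\Lambda$ is block diagonal. Each diagonal block is invertible by Lemma~\ref{lem_moore} with $\sigma(\ga)=\ga^Q$, since automorphisms of $\F$ preserve independence over $\F_0$. Hence the exterior powers of $\Lambda$, whose entries are the $\det(\Lambda_{S,T})$, are invertible. The monomials $\psi_{p,T}$ are distinct, because the marks determine $T$ and then the exponent determines $p$. Therefore the $N$ sums \eqref{eq_top} are linearly independent. In particular they are nonzero, so they are the top parts, and \eqref{eq_wt1} holds.

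An element $h\in C_{s-2}$ is a constant plus a combination of factors of degree at most $s-2$. So \eqref{eq_wt2} follows from \eqref{eq_wt1} and from \eqref{eq_prod} with $n=|S|+1\le K$.
\end{IEEEproof}

Let $\calP$ be the set of the $N$ products $x^pr_S$, and let $V$ be its span. Adjoin reduced monomials to $\calP$ to obtain a set $\calB$ whose top parts form a basis of $A$. Top parts cannot cancel, so the weight of a nontrivial combination of elements of $\calB$ is the largest weight of an element used. In particular $\calB$ is a basis of $A$.

The interpolation space is now
\[
	I_v=\set{f(z-v)\mid f\in V}\subset Vz\oplus A .
\]
On $Vz\oplus A$ we use the basis $\calP z\cup\calB$. We set
\[
	\gd(fz)=\gd(f)+(1,\Phi(s-1))\qquad\text{for }f\in\calP,
\]
and order this basis by weight, breaking ties arbitrarily. Each basis element carries a \emph{ballot}, which is a subset of $\set{0,1,\dots,k}$. The ballot of $x^pr_Sz$ is $S\cup\set{0}$, the ballot of $x^pr_S$ is $S$, and the adjoined monomials have empty ballots. The number of \emph{votes for} $l$ is the number of elements of $\LM(I_v)$ whose ballot contains $l$.

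\begin{lem}\label{lem_near}
If $v=r_l+h+e$ with $0\le l\le k$ and $h\in C_{s-2}$, then $l$ gets at least $N-\wt(e)$ votes.
\end{lem}

\begin{IEEEproof}
Let $c=r_l+h$. The space $I_c$ has the basis $fz+fr_l+fh$, where $f=x^pr_S$ runs through $\calP$. By \eqref{eq_wt2}, $fh$ involves only basis elements of weight less than $\gd(fz)$.

If $l=0$, then $fr_l=0$. If $l\in S$, then $fr_l=f$, because $r_l^2=r_l$. In these two cases the leading monomial is $fz$. Otherwise $fr_l=x^pr_{S\cup\set{l}}$ belongs to $\calP$. By \eqref{eq_wt1} its weight is $\gd(f)+(1,\Phi(s_l))>\gd(fz)$, so it is the leading monomial.

These $N$ leading monomials are distinct, so they make up $\LM(I_c)$. All their ballots contain $l$. Finally, $f(z-v)=f(z-c)$ for every $f\in V$ that vanishes at the error positions. Hence $\dim(I_v\cap I_c)\ge N-\wt(e)$, and \eqref{eq_lm} applies.
\end{IEEEproof}

\begin{prop}\label{prop_elim}
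If $l$ has the fewest votes, then every element of $r_l+C_{s-2}$ is at distance at least $\tau$ from $v$.
\end{prop}

\begin{IEEEproof}
There are $N$ ballots cast, and each nonempty subset of $\set{0,\dots,k}$ is the ballot of exactly $N/2^k$ basis elements. So the total number of votes is at most
\[
	\frac{NK}{2}+\frac{N}{2^k}\sum_{j>K/2}\Bigl(j-\frac K2\Bigr)\binom Kj
	=\frac{NK}{2}+\frac{N}{2^k}\cdot\frac K4\binom{K}{K/2}
	=\frac{NK}{2}(1+\gb).
\]
Here the sum telescopes, by $(j-\frac K2)\binom Kj=\frac K2\bigl(\binom{K-1}{j-1}-\binom{K-1}{j}\bigr)$. Thus $l$ gets at most $N(1+\gb)/2$ votes. If $v=r_l+h+e$ with $h\in C_{s-2}$, then Lemma~\ref{lem_near} and \eqref{eq_N} give $\wt(e)\ge N(1-\gb)/2\ge\tau$.
\end{IEEEproof}

It remains to find admissible polynomials in a long list.

\begin{lem}\label{lem_select}
Let $\calL$ be a set of more than $q$ polynomials in the span of $x^s,x^{s+2},\dots,x^d$. Then one can find $\mu_0,\dots,\mu_k\in\calL$ such that $\mu_1-\mu_0,\dots,\mu_k-\mu_0$ are admissible.
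\end{lem}

\begin{IEEEproof}
Using a basis of $\F$ over $\F_0$, write each polynomial as a string over $\F_0$, beginning with the coefficient of $x^d$. Split $\calL$ by the symbol at the first position where its strings are not all equal. Keep a largest class, set aside one string from another class, and repeat on the class kept. Since $|\calL|>q\ge|\F_0|^{k-1}$, this can be done $k$ times.

Let $\mu_0$ be any string of the last class. The $k$ strings set aside first differ from $\mu_0$ at $k$ distinct positions. Hence their differences with $\mu_0$ that share a degree have leading coefficients independent over $\F_0$. We number them by increasing degree.
\end{IEEEproof}

\subsection{Decoding Algorithm}

\paragraph{Initialization} Let $v$ be the received vector, and let $\calL=\set{0}$. Perform the next two steps for $s=d,d-2,\dots,1$.

\paragraph{Extension} Replace $\calL$ with $\set{\mu+wx^s\mid\mu\in\calL,\ w\in\F}$.

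\paragraph{Voting} While $|\calL|>q$, do the following. Select $\mu_0,\dots,\mu_k$ by Lemma~\ref{lem_select}, and let $g_l=\mu_l-\mu_0$. Count the votes with the vector $v-\ev(\mu_0)$ in place of $v$. Remove from $\calL$ one $\mu_l$ whose index $l$ has the fewest votes.

\paragraph{Termination} Among the vectors $\ev(\mu)+w_0$ with $\mu\in\calL$ and $w_0\in\F_2$, output those at distance less than $\tau$ from $v$.

\subsection{Proof of the Algorithm}

\begin{thm}\label{thm_list}
Let $K\ge2$ be even with $K^2d<2^{\lfloor m/K\rfloor}$, and let $\tau$ be as in \eqref{eq_tau}. The algorithm outputs all codewords of $C_d$ at distance less than $\tau$ from $v$. It uses $O(dq^5)$ operations in $\F$, with an absolute implied constant.
\end{thm}

\begin{IEEEproof}
Let $c=\ev(g)+\gw_0$, with $g\in L_d$, be such a codeword. Let $g^{(s)}$ be the sum of the terms of $g$ of degree at least $s$. Initially $g^{(d+2)}=0\in\calL$. If $g^{(s+2)}\in\calL$ before the extension at $s$, then $g^{(s)}\in\calL$ after it. Suppose $g^{(s)}$ is selected as $\mu_l$ in a vote. Then $c-\ev(\mu_0)$ lies in $r_l+C_{s-2}$, and its distance from $v-\ev(\mu_0)$ is less than $\tau$. By Proposition~\ref{prop_elim}, $g^{(s)}$ is not removed. Hence $g\in\calL$ at the end, and $c$ is output.

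The list never has more than $q^2$ elements, so there are at most $dq^2$ votes. Each costs a selection and linear algebra in dimension at most $2q$, which is $O(q^3)$.
\end{IEEEproof}

The values $K=4$ and $K=6$ give the fractions $5/16$ and $11/32$ in Table~\ref{tab}. The last column is the following.

\begin{cor}
Fix $0<\epsilon<1/2$. For all sufficiently large $q$ and all odd $d\le q^{\epsilon^2}$, the code $C_d$ can be list decoded from $(1/2-\epsilon)q$ errors in $O(dq^5)$ operations.
\end{cor}

\begin{IEEEproof}
Let $K$ be the largest even integer less than $\epsilon^{-2}$. Then $K\ge\epsilon^{-2}-2>\epsilon^{-2}/2$, so $\gb\le K^{-1/2}<2\epsilon$. Also $d/Q\le2q^{\epsilon^2-1/K}$ tends to zero. Hence $\tau/q$ tends to $(1-\gb)/2>1/2-\epsilon$.
\end{IEEEproof}

\section{Quadratic Characters}\label{sec_quad}

Now let $q$ be an odd prime power, and let $\chi(\ga)=\ga^{(q-1)/2}$ be the quadratic character of $\F$. Let $d\ge1$ be any integer, and let $g\in\F[x]$ be monic and squarefree of degree at most $d$. Suppose $v:\F\to\set{0,1,-1}$ differs from $\chi\circ g$ at $t$ points, where
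\begin{equation}\label{eq_t}
	t<\frac q4-\frac{d+1}{2}\sqrt q .
\end{equation}
Weil's bound on the distance between two vectors $\chi\circ g$ is $q/2-d\sqrt q+O(\sqrt q)$, so this radius is within $O(\sqrt q)$ of half of that bound.

The code is not linear, and the vote will be on whether a given point is a root of $g$. Recognizing roots by multiplicities modulo $q$ is an idea of \cite{kopparty}, where it is applied to a single solution of an interpolation problem. We apply it to a whole interpolation space, which is allowed to contain misleading elements as long as their leading terms are outvoted.

Let $M=\lceil\sqrt q\,\rceil$, $\kappa=\lceil d/2\rceil$, $H=(q-1)/2$, and $D=d+H+M-\kappa-1$. By \eqref{eq_t} we have $d+1<\sqrt q/2$, and so $\kappa<M\le H$. Define $u$ and the lift $\hat v$ as in Section~\ref{sec_unique}, with the present $M$. Let $V$ be the span of the $x^iu^j$ with $j<M$ and $i+j<D$. Let $I_v\subset\F[x]$ be the space of remainders of $\hat vf$ modulo $u^M$, for $f\in V$. Then
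\begin{equation}\label{eq_dimI}
	\dim I_v\le MD-M(M-1)/2 .
\end{equation}

\begin{lem}\label{lem_half}
There is a subspace $J\subset I_v$ with $2\dim J>\dim I_v$, all of whose elements have the form $E(x,x^q)\,g^{(q+1)/2}$ with $E\in\F[X,X']$ and $\deg_XE<H$.
\end{lem}

\begin{IEEEproof}
Let $Y=g(X)\sqrt{g(X+U)/g(X)}\in\F[X,1/g][[U]]$, where the square root has constant term $1$. The coefficient of $U^j$ in $Y$ is a rational function of degree at most $d-j$. Let $E$ range over the polynomials with $\deg_XE<H$ and $\deg_{X'}E<M-\kappa$, and write
\[
	E(X,X+U)\,Y=\sum_{j\ge0}Z_j(X)U^j,\qquad \deg Z_j<D-j .
\]
We impose two sets of linear conditions on $E$.

First we require that $Z_0,\dots,Z_{M-1}$ be polynomials. The number of independent conditions may be counted over the algebraic closure $\bar\F$. Let $P$ be a root of $g$, and put $T=X-P$. As $P$ is simple, $Y$ is $T\sqrt{1+U/T}$ times a unit of $\bar\F[[T,U]]$. So the condition at $P$ is that $E(X,X+U)\,T\sqrt{1+U/T}$ have no negative powers of $T$ modulo $U^M$. The homogeneous part of degree $n-1$ of $E(X,X+U)$ in $T,U$ has $n$ coefficients. It contributes only terms $T^{n-j}U^j$, of which those with $n<j<M$ must vanish. Hence $P$ imposes at most
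\[
	\sum_{n=1}^{M-2}\min\set{n,M-1-n}\le(M-1)^2/4
\]
independent conditions. When these hold at all roots, $Z=\sum_{j<M}Z_j(x)u^j$ belongs to $V$.

Second we require that $(x-\ga)^M$ divide $Z$ at each of the $t$ error positions $\ga$. Let $J$ consist of the polynomials $F=E(x,x^q)\,g^{(q+1)/2}$ for which $E$ satisfies all these conditions. The map $E\mapsto F$ is injective, so
\begin{equation}\label{eq_dimJ}
	\dim J\ge H(M-\kappa)-d(M-1)^2/4-Mt .
\end{equation}

We show that $J\subset I_v$. Let $\ga\in\F$ with $g(\ga)\ne0$. In $\F[[x-\ga]]$, both $Y(x,u)$ and $g^{(q+1)/2}$ are square roots of $g(x)g(x^q)=g^{q+1}$. Their values at $\ga$ are $g(\ga)$ and $\chi(g(\ga))g(\ga)$. Hence
\[
	F\equiv\chi(g(\ga))\,Z\pmod{(x-\ga)^M}.
\]
This also holds if $g(\ga)=0$, as both sides are then congruent to zero. By the second set of conditions, we may replace $\chi(g(\ga))$ with $v(\ga)$. Thus $F\equiv\hat vZ$ modulo $u^M$. Since
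\[
	\deg F\le H-1+q(M-\kappa-1)+\kappa(q+1)<qM,
\]
we have $F\in I_v$.

Finally, by \eqref{eq_dimI} and \eqref{eq_dimJ},
\[
	\begin{split}
	\frac{2\dim J-\dim I_v}{M}
	&\ge\frac q2-2t-\frac{(d+1)M}{2}-\kappa\Bigl(\frac qM-1\Bigr)+\frac{\kappa-d/2}{M}\\
	&\ge\frac q2-2t-\frac{d+1}{2}\Bigl(M-1+\frac qM\Bigr)
	\ge\frac q2-2t-(d+1)\sqrt q ,
	\end{split}
\]
which is positive by \eqref{eq_t}.
\end{IEEEproof}

For $P\in\bar\F$, let $O_P$ be the set of orders of vanishing at $P$ of the nonzero elements of $I_v\otimes\bar\F$. These are the exponents of the leading monomials for the order $1>x-P>(x-P)^2>\cdots$. An element of $O_P$ \emph{votes for} $P$ if its remainder modulo $q$ exceeds $q/2$.

\begin{prop}\label{prop_root}
A point $P\in\bar\F$ is a root of $g$ if and only if more than half of the elements of $O_P$ vote for $P$.
\end{prop}

\begin{IEEEproof}
Let $E\ne0$ with $\deg_XE<H$. Expanding $E$ in the products $(X-P)^i(X'-P^q)^j$ expresses $E(x,x^q)$ in the powers $(x-P)^{i+qj}$ with $i<H$. So the order of $E(x,x^q)$ at $P$ has remainder in $[0,H-1]$. The factor $g^{(q+1)/2}$ leaves this remainder unchanged if $g(P)\ne0$, and moves it into $[(q+1)/2,q-1]$ if $g(P)=0$. By Lemma~\ref{lem_half} and \eqref{eq_lm}, more than half of $O_P$ comes from $J\otimes\bar\F$.
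\end{IEEEproof}

The points worth testing are the zeros of a Wronskian, as in the theory of St\"ohr and Voloch \cite{sv}.

\begin{thm}\label{thm_quad}
If \eqref{eq_t} holds, then $g$ can be computed from $v$ and $d$ in time polynomial in $q$.
\end{thm}

\begin{IEEEproof}
Let $f_1,\dots,f_n$ be a basis of $I_v$. Define the $n\times qM$ matrix $B(x)$ over $\F[x]$ by $f_i(x+T)=\sum_jB_{i,j}(x)T^j$. Then $O_P$ is the set of pivot columns of $B(P)$, that is, of the columns not in the span of the earlier ones. Let $O$ be the set of pivot columns of $B(x)$ over $\F(x)$, and let $W\ne0$ be the $n\times n$ minor on these columns.

Suppose $W(P)\ne0$. The columns in $O$ remain independent at $P$, and specialization cannot increase a rank. So every initial segment of columns has the same rank in $B(P)$ as in $B(x)$, and $O_P=O$. Thus the vote has the same outcome at all points with $W(P)\ne0$. Some of these points are not roots of $g$, so by Proposition~\ref{prop_root} none of them is.

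The degree of $W$ is at most $(qM)^2$. We compute $W$ by linear algebra over $\F[x]$, and factor it by Berlekamp's algorithm \cite{berlekamp}, which is deterministic and polynomial in $q$ and the degree. For each monic irreducible factor $\pi$, we hold the vote at its root in the field $\F[x]/(\pi)$. The product of the distinct factors that win a majority is $g$.
\end{IEEEproof}

\section{Final Remarks}\label{sec_final}

Voting among leading terms decodes binary dual BCH codes up to half of the Carlitz--Uchiyama bound, so the unique decoding radius is optimal whenever that bound is the true distance. For degrees up to a small power of $q$, it also list decodes them from any fixed fraction of errors below one half.

Theorem~\ref{thm_list} does not reach the Johnson radius of the bound. In particular, for $d$ near $\sqrt q$ we do not know how to pass the fraction $1/4$, although the lists are known to be short well beyond it when $d=o(\sqrt q)$. Characters of order greater than two are not treated here, and we have made no attempt to lower the exponents in the running times.

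\end{document}
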